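\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\swapnumbers

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{MT*}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}

\newenvironment{borel}
{\par\smallskip\refstepcounter{equation}\noindent\textbf{\theequation.}}
{\par\smallskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\Bor}{\mathfrak{X}}
\newcommand{\Cech}{\mathcal{X}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ind}{ind}

\numberwithin{equation}{section}

\title{Tits indexes and the degree 5 invariant of $E_8$}
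\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

All fields in this paper have characteristic 0. Let $G$ be a group of type $E_8$ over a field $k$. Its \emph{Rost invariant}
\[
r(G) \in H^3(k, \Q/\Z(2))
\]
is killed by 60, so $15r(G)$ generates the same subgroup as the 2-primary part of $r(G)$. When $15r(G)=0$ there is a second invariant
\[
u(G) \in H^5(k,\Z/2\Z),
\]
constructed by Semenov \cite[Th.~8.7]{Se} and computed in examples by Garibaldi and Semenov \cite{GS}. Together the two invariants detect splitting:
\begin{equation} \label{split}
\parbox{4.2in}{\emph{$G$ splits over some extension of odd degree if and only if $15r(G)=0$ and $u(G)=0$.}}
\end{equation}

After asking whether $G$ is split, one asks which parabolic subgroups it has. Number the vertices of the Dynkin diagram $\Delta$ as in Bourbaki. For $\Theta \subseteq \Delta$, let $X_\Theta$ be the variety of parabolic subgroups of $G$ whose Levi subgroups have diagram $\Delta\setminus\Theta$. We abbreviate $X_{\{i\}}$ to $X_i$ and $X_\Delta$ to $\Bor$. The \emph{Tits $2$-index} $\ind_2(G)$ is the set of $i$ such that $X_i$ has a closed point of odd degree. It is the set of circled vertices in the Tits index of $G$ over every sufficiently large extension of odd degree. By \cite{Ti} and \cite{DCG} it takes six values:
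\begin{equation} \label{six}
\begin{array}{c|cccccc}
\ind_2(G) & \emptyset & \{8\} & \{1\} & \{1,8\} & \Lambda := \{1,6,7,8\} & \Delta \\ \hline
\text{anisotropic kernel} & E_8 & E_7 & D_7 & D_6 & D_4 & \text{none}
\end{array}
\end{equation}
We call $G$ \emph{$2$-isotropic} if $\ind_2(G)\ne\emptyset$ and \emph{$2$-split} if $\ind_2(G)=\Delta$.

For $p=3$ and $p=5$, the analogous $p$-index is determined by the subgroup generated by the $p$-primary part of $r(G)$, see \cite[\S10]{GPS} and \cite{DCG}. The compact real form shows that this fails for $p=2$. The invariant $u$ repairs that example, but it is not defined for any group in the four middle columns of \eqref{six}. One can, however, evaluate it over the extensions of $k$ that kill $15r(G)$. We prove that this is enough, for every group of type $E_8$.

\begin{MT*}
Let $G$ and $G'$ be groups of type $E_8$ over $k$. The following are equivalent:
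\begin{enumerate}
\item $15r(G)$ and $15r(G')$ generate the same subgroup of $H^3(k,\Q/\Z(2))$, and $u(G_K)=u(G'_K)$ for every extension $K/k$ that kills this subgroup.
\item For every extension $K/k$, the group $G_K$ is $2$-split if and only if $G'_K$ is.
\item For every extension $K/k$, we have $\ind_2(G_K)=\ind_2(G'_K)$.
\item For every $\Theta\subseteq\Delta$, the varieties $X_\Theta$ of $G$ and $X'_\Theta$ of $G'$ have isomorphic Chow motives with coefficients in $\FF$.
\end{enumerate}
\end{MT*}

Condition (4) is called \emph{motivic equivalence modulo $2$}. Its equivalence with (3) is De~Clercq's theorem \cite{DC17}, and the equivalence of (1) and (2) follows from results of Rost and Semenov. The new implication is (2)~$\Rightarrow$~(3). Adding what is known at the odd primes, we get the classification of groups of type $E_8$ up to motivic equivalence:
\begin{equation}
\parbox{4.2in}{\emph{$G$ and $G'$ are motivic equivalent modulo every prime if and only if $r(G)$ and $r(G')$ generate the same subgroup and $u(G_K)=u(G'_K)$ whenever these are defined.}}
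\end{equation}

The Main Theorem also gives isotropy criteria. For example, let $G$ be obtained by Tits's construction from an octonion algebra $O$ and an Albert algebra $A$. The calculation in \cite{GS} requires $f_3(O)=f_3(A)$. With no restriction on $O$ and $A$, we determine $\ind_2(G)$ in \S\ref{Tits.sec}; in particular:
\begin{equation}
\parbox{4.2in}{\emph{$G$ is $2$-isotropic if and only if $f_5(A)$ vanishes over every extension of $k$ where $f_3(O)=f_3(A)$.}}
\end{equation}

The closest earlier results concern smaller groups. For $E_7$ with trivial Tits algebras, Garibaldi, Petrov and Semenov \cite{GPS} related the Rost invariant and the $J$-invariant to the 2-index, and Geldhauser, Henke and Zhykhovich \cite{GHZ} sharpened their isotropy criterion. We borrow a strategy that goes back to Karpenko's work on involutions \cite{Ka:hyp}: descend motivic summands from a function field until only a binary motive is left. The device of comparing the Tate motives in two equivalent varieties is used for $^2E_6$ in \cite{GHZ}. For $E_8$ the difficulty is that the summands to be descended might break up over the function field. We control them through their canonical dimensions, which we read off from the second group $G'$.

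All our conclusions hold only up to extensions of odd degree, and we prove nothing new about Serre's Conjecture II. A natural strengthening of our isotropy criterion is left open in \ref{question}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Upper motives and canonical dimension}

\begin{borel} \label{conv}
A \emph{flag variety} is a projective homogeneous variety under a semisimple group of inner type. We write $\Ch$ for Chow groups modulo 2, $M(X)$ for the Chow motive of $X$ with coefficients in $\FF$, and $\{j\}$ for the Tate shift. A bar denotes extension to a splitting field. A class in $\Ch(\bar X)$ is \emph{$K$-rational} if it comes from $\Ch(X_K)$, and \emph{rational} if it is $k$-rational.

A variety is \emph{$2$-isotropic} if it has a closed point of odd degree. We write $Y\succeq X$ if $X$ is 2-isotropic over $k(Y)$. This relation is transitive on flag varieties, and we write $X\sim Y$ if it holds in both directions.

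By transfer and specialization, the rational classes on flag varieties and their products do not change when $k$ is replaced by an extension of odd degree, or by the function field of a 2-isotropic flag variety. By Rost nilpotence \cite{CGM}, neither do motivic decompositions. In particular, if $X \sim X'$, then the fields $k(X)$ and $k(X')$ are interchangeable in everything that follows; compare both with $k(X\times X')$.
\end{borel}

\begin{borel} \label{upper}
We use the following facts.

(a) Summands of motives of flag varieties satisfy the Krull--Schmidt theorem. Some power of each endomorphism is idempotent, so an endomorphism of an indecomposable summand is nilpotent or invertible. The \emph{upper motive} $U(X)$ is the indecomposable summand of $M(X)$ with $\Ch_0(\bar U(X))\neq0$. We have $U(X)\simeq U(Y)$ if and only if $X\sim Y$. Every indecomposable summand of the motive of a flag variety of $G$ has the form $U(X_\Sigma)\{j\}$ for some $\Sigma$ and $j$. See \cite[\S2 and Th.~3.5]{Ka:upper}.

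(b) Let $d(X)$ be the largest $j$ with $\Ch_j(\bar U(X))\ne0$. By \cite[\S5]{Ka:ICM},
\[
U(X)^*\simeq U(X)\{-d(X)\},
\]
and $d(X)$ is the canonical 2-dimension of $X$. That is, $d(X)$ is the least $d$ such that every field $L$ with $X(L)\neq\emptyset$ has an odd-degree extension containing a subfield $L_0\supseteq k$ with $X(L_0)\ne\emptyset$ and transcendence degree at most $d$ over $k$. It vanishes exactly when $X$ is 2-isotropic, and it cannot increase under field extension.

(c) The multiplicity of $\FF\{j\}$ in $M(X)$ is the rank of the intersection pairing between rational classes of dimension $j$ and of codimension $j$. It is zero if $X$ is not 2-isotropic.
\end{borel}

We put
\[
C(X):=\{\, j \mid \text{$\FF\{j\}$ is a summand of $U(X)_{k(X)}$} \,\}.
\]
This set depends only on the class of $X$ under $\sim$. It contains 0, and by duality it is stable under $j\mapsto d(X)-j$. So its largest element is $d(X)$.

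\begin{lem} \label{subadd}
If $Y\succeq X$, then $d(Y)\le d(X)+d(Y_{k(X)})$.
\end{lem}

\begin{proof}
Let $L$ be a field with $Y(L)\ne\emptyset$. Then $X_L$ is 2-isotropic. After an odd-degree extension, $L$ contains a field $L_0$ of transcendence degree at most $d(X)$ with $X(L_0)\neq\emptyset$. We have
\[
d(Y_{L_0})=d(Y_{L_0(X)})\le d(Y_{k(X)}).
\]
Now apply \ref{upper}(b) to $Y_{L_0}$ and the extension $L/L_0$.
\end{proof}

The next lemma is a form of the going-down theorems of Karpenko \cite[Prop.~4.6]{Ka:hyp} and De~Clercq \cite{DC13}. Its hypothesis involves only canonical dimensions, so it allows $U(Y)_F$ to be decomposable.

\begin{lem} \label{down}
Let $Y\succeq X$ and $F=k(X)$, and suppose that $d(Y_F)=d(Y)$. If $U(Y_F)\{j\}$ is a summand of $U(X)_F$, then $U(Y)\{j\}\simeq U(X)$.
\end{lem}

\begin{proof}
Let $M'$ be a shift of a summand of $M(X)$, and let $h\colon U(Y)_F\to M'_F$ be a morphism. The class $h_*(\pt)$ is rational over $F(Y)=k(Y)(X)$, hence over $k(Y)$ by \ref{conv}. Lifting it to a cycle on $Y\times X$ and composing with the projectors, we find:
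\begin{equation} \label{lift}
\parbox{4.2in}{\emph{There is a morphism $U(Y)\to M'$ over $k$ that has the same effect as $h$ on $\Ch_0(\bar U(Y))$.}}
\end{equation}

Put $N=U(Y)\{j\}$, $M=U(X)$ and $e=d(Y)+j$. The groups $\Ch_j(\bar N)$ and $\Ch_e(\bar N)$ have dimension 1, the latter by duality. By hypothesis there are morphisms $f\colon N_F\to M_F$ and $g\colon M_F\to N_F$ such that $gf$ is the identity on $\Ch_j(\bar N)$. By \eqref{lift} we may assume that $f$ is defined over $k$.

Some power of $gf$ is an idempotent, and its image contains a copy of $U(Y_F)\{j\}$. Since $d(Y_F)=d(Y)$, this image has nonzero $\Ch_e$. Therefore $gf$ is the identity on $\Ch_e(\bar N)$.

We have $N^*\simeq U(Y)\{-e\}$, so \eqref{lift} applies to the dual of $g$. It gives a morphism $g_1\colon M\to N$ over $k$ that agrees with $g$ on $\Ch_e(\bar M)$. Then $g_1f$ is not nilpotent, so it is invertible. Thus $N$ is a summand of the indecomposable motive $M$.
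\end{proof}

\begin{lem} \label{gap}
Let $F=k(X)$. Suppose that $X$ is not $2$-isotropic and that $U(X)_F$ is a sum of Tate motives. Let $b$ be the least positive element of $C(X)$.
\begin{enumerate}
\item Every $F$-rational class in $\Ch^i(\bar X)$ with $i<b$ is rational.
\item If $\FF\{b\}$ occurs only once in $M(X)_F$, then $\deg(y\cdot w)$ is even for every rational $y\in\Ch^b(\bar X)$ and every $F$-rational $w\in\Ch_b(\bar X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $U=U(X)$. An $F$-rational class $z\in\Ch^i(\bar X)$ lifts to a rational class $1\times z+\sum a_m\times z_m$ on $\bar X\times \bar X$, where the $a_m$ have codimension between 1 and $i$. If $i<b$, the projector defining $U$ fixes $1$ and kills every $a_m$. So $1\times z$ is rational, and so is its restriction $z$ to the diagonal. This proves (1).

Suppose that (2) fails for $y$. The pairing in \ref{upper}(c) has rank 1 over $F$, so $\deg(y\cdot w_0)$ is odd, where $w_0$ generates $\Ch_b(\bar U)$. The $F$-rational class $w_0$ lifts to a morphism $U\{b\}\to U$ over $k$ sending $\pt$ to $w_0$. Multiplication by $y$ gives a morphism $U\to U\{b\}$ sending $w_0$ to $\pt$. The composite endomorphism of $U\{b\}$ is not nilpotent, so $U\{b\}\simeq U$. This is absurd.
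\end{proof}

We also need the theorem on binary motives, due to Izhboldin and Vishik \cite{IV} for quadrics; for other varieties see \cite[\S\S6, 7]{Se}. We recall the argument in the form we use.

\begin{thm} \label{binary}
If $U(X)_{k(X)}\simeq\FF\oplus\FF\{d\}$, then $d+1$ is a power of $2$.
\end{thm}

\begin{proof}
Let $\Cech$ be the motive of the \v{C}ech simplicial scheme of $X$, and use motivic cohomology modulo 2. As in the cited papers, there is an exact triangle
\[
\Cech\{d\}\to U(X)\to\Cech\to\Cech\{d\}[1].
\]
Its last arrow is a class $\mu\in H^{2d+1,d}(\Cech)$, which is nonzero because $U(X)$ is indecomposable. Since $H^{a,b}(U(X))=0$ for $a>2b$, multiplication by $\mu$ is a map $H^{a-2d-1,b-d}(\Cech)\to H^{a,b}(\Cech)$ that is surjective for $a>2b$ and bijective for $a>2b+1$. Hence $\mu^2\ne0$, and $H^{2j+1,j}(\Cech)=0$ for $j<d$. The Milnor operation $Q_i$ sends $\mu$ into $\mu\cdot H^{2j+1,j}(\Cech)$ with $j=2^i-1$, so $Q_i(\mu)=0$ whenever $2^i-1<d$.

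On the other hand, $\mu^2=\beta P^d(\mu)$ by \cite[Th.~3.8]{Vo}. The quotient of the motivic Steenrod algebra by the left ideal generated by the $Q_i$ is a free $H^{*,*}(k)$-module on generators of bidegrees $(2j,j)$, see \cite[\S6]{Ho}. It therefore vanishes in bidegree $(2d+1,d)$. So $\beta P^d=\sum\theta_iQ_i$, and for reasons of weight only indices with $2^i-1\le d$ occur. As $\mu^2\ne0$, we must have $2^i-1=d$ for some $i$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The $J$-invariant over function fields}

\begin{borel} \label{J.def}
From now on $G$ has type $E_8$, and $E_8$ denotes the split group. By \cite{Kac}, we have
\[
R:=\Ch^*(E_8)=\FF[x_3,x_5,x_9,x_{15}]/(x_3^8,x_5^4,x_9^2,x_{15}^2),
\]
where $x_d$ has codimension $d$. Let $I(G)\subset R$ be the ideal generated by the images of the rational classes of positive codimension under the surjection $\Ch(\bar\Bor)\to R$. It is a bi-ideal of the Hopf algebra $R$, see \cite[\S4]{PS21}. By \cite{PSZ} and \cite{PS21}, the algebra $R/I(G)$ and the motive $\bar U(\Bor)$ both have Poincar\'e polynomial
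\begin{equation} \label{poincare}
\prod_{i=1}^4\frac{t^{d_i2^{j_i}}-1}{t^{d_i}-1},\qquad (d_1,d_2,d_3,d_4)=(3,5,9,15),
\end{equation}
where $J(G)=(j_1,j_2,j_3,j_4)$ is the \emph{$J$-invariant}. So $d(\Bor)$ is the degree of \eqref{poincare}, and $G$ is 2-split if and only if $J(G)=0$. The $j_i$ cannot increase under field extension, and the table in \cite{PSZ} gives
\[
j_1\ge j_2\ge j_3\quad\text{and}\quad j_1\le j_2+1.
\]
The polynomial \eqref{poincare} is a product of factors $1+t^e$ with distinct exponents $e\in\{3,6,12,5,10,9,15\}$, so it determines $J(G)$.
\end{borel}

Let $P_\Theta$ be a parabolic subgroup of $E_8$ of type $\Theta$, let $L_\Theta$ be the derived group of a Levi subgroup, and let $I_\Theta$ be the kernel of $R\to\Ch^*(L_\Theta)=\Ch^*(P_\Theta)$. The map $E_8\to E_8/P_\Theta$ is trivial over each Schubert cell. Hence $R\to \Ch^*(L_\Theta)$ is onto, and $I_\Theta$ is generated by the pullbacks of the Schubert classes of positive codimension. From \cite{Kac} we obtain the following table, in which $J_\Theta$ is the tuple for which \eqref{poincare} is the Poincar\'e polynomial of $R/I_\Theta$.
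\begin{center}
\begin{tabular}{c|c|c|l|l}
$\Theta$ & $L_\Theta$ & $J_\Theta$ & degrees occurring in $R/I_\Theta$ & $I_\Theta$ generated in\\ \hline
$\{8\}$ & $E_7$ & $(1,1,1,0)$ & $0,3,5,8,9,12,14,17$ & $6,10,15$\\
$\{1\}$ & $\Spin_{14}$ & $(2,1,0,0)$ & $0,3,5,6,8,9,11,14$ & $9,10,12,15$\\
$\{1,8\}$ & $\Spin_{12}$ & $(1,1,0,0)$ & $0,3,5,8$ & $6,9,10,15$\\
$\Lambda$ & $\Spin_8$ & $(1,0,0,0)$ & $0,3$ & $5,6,9,15$
\end{tabular}
\end{center}

The next lemma is close to the calculations in \cite{PS10}. We compare tuples componentwise.

\begin{lem} \label{J.lem}
Let $\Theta$ be one of the four sets in the table, and put $F=k(X_\Theta)$. Then $I(G_F)=I(G)+I_\Theta$. Moreover:
\begin{enumerate}
\item If $\Theta\subseteq\ind_2(G)$, then $J(G)\le J_\Theta$.
\item If $J(G)\le J_\Theta$, then $J(G_F)=J(G)$.
\item If $j_1\ne0$, then $\ind_2(G_{k(X_\Lambda)})=\Lambda$. If $j_2\ne0$, then $\ind_2(G_{k(X_{\{1,8\}})})=\{1,8\}$.
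\end{enumerate}
\end{lem}

\begin{proof}
The $F$-rational classes on $\Bor$ are the restrictions of the classes on $\Bor\times X_\Theta$. The $G$-orbits in this product are affine space bundles over $\Bor$, so their closures generate $\Ch(\Bor\times X_\Theta)$ as a module over $\Ch(\Bor)$. Restricting these closures to $\bar\Bor\times\pt$ and pulling back to $E_8$ gives the closures of the double cosets $P_\Theta wB$, where $B$ is a Borel subgroup. Up to $g\mapsto g^{-1}$, these are the pullbacks of the Schubert varieties of $E_8/P_\Theta$. As $I_\Theta$ is stable under inversion, $I(G_F)=I(G)+I_\Theta$.

In case (1) we have $I(G)=I(G_F)\supseteq I_\Theta$ by \ref{conv}, whence the claim.

For (2) we must show that $I_\Theta\subseteq I(G)$. By the table, $R/I(G)$ vanishes in every degree where $I_\Theta$ has a generator, with one exception: degree 9, when $\Theta=\{1\}$ and $j_1=2$. In that case $j_2=1$ by \ref{J.def}. Both bi-ideals then vanish in degrees less than 9 and contain a nonzero element of degree 9, and these elements must be primitive. The degree 9 part of $R$ has basis $x_9$, $x_3^3$, and $x_3^3$ is not primitive. So the two elements coincide.

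Finally, $I_\Lambda$ has no element of degree 3 and $I_{\{1,8\}}$ has none of degree 5. So $j_1$ stays nonzero over $k(X_\Lambda)$, and $j_2$ stays nonzero over $k(X_{\{1,8\}})$. Together with (1) and \eqref{six}, this gives (3).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tate motives in flag varieties of isotropic groups}

\begin{borel} \label{tate}
Let $\Theta\subsetneq\Psi\ne\Delta$ be two of the sets in \eqref{six}. Suppose that $G$ has 2-index $\Theta$ over $k$ and $\Psi$ over an extension $F$. After extensions of odd degree, we may assume that these are the actual Tits indexes. For $i\in\Psi\setminus\Theta$, let $Y_i$ be the flag variety of type $i$ of the anisotropic kernel of $G$. Then $Y_i\sim X_i$, and $Y_i=X_i$ if $\Theta=\emptyset$.

By \cite[Th.~7.5]{CGM}, the motive $M(Y_i)_F$ is a sum of shifted motives of flag varieties of the anisotropic kernel of $G_F$. There is one term for each orbit of a minimal parabolic $F$-subgroup. The orbits with an $F$-point are the cells of the relative Bruhat decomposition, and each contributes one Tate motive, shifted by its dimension. The other orbits contribute no Tate motives, by \ref{upper}(c).

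The relative Weyl group of $G_F$ is generated by reflections $s_j$ for $j\in\Psi$. Give $s_j$ the weight $\dim X_\Psi-\dim X_{\Psi\setminus\{j\}}$. For $\Sigma\subseteq\Psi$, let $W_\Sigma$ be the Poincar\'e polynomial, with respect to the weighted length, of the subgroup generated by the $s_j$ with $j\in\Sigma$. Then the multiplicity of $\FF\{m\}$ in $M(Y_i)_F$ is the coefficient of $t^m$ in
\[
T_i:=W_{\Psi\setminus\Theta}\,/\,W_{\Psi\setminus(\Theta\cup\{i\})}.
\]

For $\Psi=\{8\}$ and $\Psi=\{1\}$ the single reflection has weight 57 and 78 respectively. For $\Psi=\{1,8\}$ the group has type $B_2$, and $s_8,s_1$ have weights $12,33$. For $\Psi=\Lambda$ it has type $F_4$, and $s_8,s_7,s_6,s_1$, in the order of the diagram, have weights $1,1,8,8$. Write
\[
[n]:=1+t^n,\qquad p:=1+t+t^2,\qquad q:=1+t^8+t^{16}.
\]
In the last case, \cite{Mac} gives
\begin{gather*}
W_\Lambda=p\,q\,[1][8][9][10][17][18][27],\\
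W_{\{6,7,8\}}=p\,[1][8][9][10],\qquad W_{\{1,6,7\}}=q\,[1][8][9][17],\\
W_{\{6,7\}}=[1][8][9],\qquad W_{\{7,8\}}=p\,[1],\qquad W_{\{1,6\}}=q\,[8].
\end{gather*}
We obtain the following table. Its last column lists the exponents that occur in all the polynomials displayed for the pair $(\Theta,\Psi)$.
\begin{center}
\begin{tabular}{c|c|l|l}
$\Psi$ & $\Theta$ & polynomials & common exponents\\ \hline
$\{8\}$ & $\emptyset$ & $T_8=[57]$ & $0,57$\\ \hline
$\{1\}$ & $\emptyset$ & $T_1=[78]$ & $0,78$\\ \hline
$\{1,8\}$ & $\emptyset$ & $T_8=[12][45]$,\ \ $T_1=[33][45]$ & $0,45$\\
 & $\{8\}$ & $T_1=[33]$ & $0,33$\\
 & $\{1\}$ & $T_8=[12]$ & $0,12$\\ \hline
$\Lambda$ & $\emptyset$ & $T_8=p\,[10][18][27]$,\ \ $T_1=q\,[17][18][27]$ & $0,18,27,45$\\
 & $\{8\}$ & $T_1=q\,[17]$,\ \ $T_6=q\,[9][17]$,\ \ $T_7=[1][9][17]$ & $0,17$\\
 & $\{1\}$ & $T_8=p\,[10]$,\ \ $T_7=p\,[9][10]$,\ \ $T_6=[8][9][10]$ & $0,10$\\
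 & $\{1,8\}$ & $T_7=[1][9]$,\ \ $T_6=[8][9]$ & $0,9$
\end{tabular}
\end{center}
In each row, every common exponent has coefficient 1 in the first polynomial displayed. For $(\Theta,\Psi)=(\emptyset,\Lambda)$ this is true of $T_1$ as well.
\end{borel}

\begin{defn}
We say that $G$ \emph{jumps from $\Theta$ to $\Psi$} if $\ind_2(G)=\Theta\subsetneq\Psi$ and $\ind_2(G_{k(X_i)})=\Psi$ for every $i\in\Psi\setminus\Theta$.
\end{defn}

In that case $X_i\sim X_\Psi$ for all $i\in\Psi\setminus\Theta$, so $U(X_\Psi)$ is a summand of every $M(Y_i)$. The table gives:

\begin{lem} \label{cells}
Suppose that $G$ jumps from $\Theta$ to $\Psi\ne\Delta$. Then $C(X_\Psi)$ consists of common exponents for $(\Theta,\Psi)$, and each occurs in $U(X_\Psi)_{k(X_\Psi)}$ with multiplicity $1$. In particular, $\Psi$ and $d(X_\Psi)$ determine $\Theta$. \qed
\end{lem}

Only one row has more than two common exponents. To handle it we use the Steenrod operation $S^1\colon\Ch^i\to\Ch^{i+1}$.

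\begin{lem} \label{steenrod}
If $\ind_2(G_F)=\Lambda$, then there are $F$-rational classes $z\in\Ch^{17}(\bar X_1)$ and $w\in\Ch_{18}(\bar X_1)$ such that $\deg(S^1(z)\cdot w)$ is odd.
\end{lem}

\begin{proof}
We may assume that the Tits index of $G_F$ is $\Lambda$. Put $v=s_7s_6s_1$. Let $C'$ and $C$ be the relative Bruhat cells in $X_1$ attached to $v$ and $s_8v$. They are Schubert cells over a splitting field, of dimensions 17 and 18. Let $Z$ be the closure of $C$ and put $w=[Z]$. Let $z$ be the Schubert class dual to the closure of $C'$. It is the class of the closure of the opposite relative cell, so it is $F$-rational.

The set $Z^\circ=C\cup C'$ is open in $Z$. It is the $\SL_2$-homogeneous bundle over $\mathbb{P}^1$ with fiber the affine space $C'$, where $\SL_2$ corresponds to the root $\alpha_8$. Write $a_j$ for the relative root obtained by restricting $\alpha_j$. The weights of the tangent space to $C'$ at its torus-fixed point are $\alpha_7$, the eight roots restricting to $a_6+a_7$, and the eight roots restricting to $a_1+a_6+a_7$. Each involves $\alpha_7$ with coefficient 1 and does not involve $\alpha_8$, so each pairs to $-1$ with $\alpha_8^\vee$. The $\SL_2$-orbit of the fixed point is a section of the bundle, and the tangent bundle of $Z^\circ$ has degree $2\pm17$ on it. Therefore $c_1(T_{Z^\circ})=[C']$ in $\Ch^1(Z^\circ)$.

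Let $S_1$ be the homological Steenrod operation \cite[Ch.~XI]{EKM}. The class $S_1[Z]$ restricts to $c_1(T_{Z^\circ})$ on the smooth open set $Z^\circ$. So the closure of $C'$ has coefficient 1 when $S_1(w)$ is written in the Schubert basis. Since $S_1$ commutes with push-forward to a point,
\[
0=\deg S_1(z\cdot w)=\deg(S^1(z)\cdot w)+\deg(z\cdot S_1(w))
\]
modulo 2, and the last term is 1.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Canonical dimensions of flag varieties of $E_8$}

The main step is to show that a jump cannot occur unless some other flag variety becomes easier to compress.

\begin{prop} \label{key}
Suppose that $G$ jumps from $\Theta$ to $\Psi\ne\Delta$, and put $F=k(X_\Psi)$. Then there is a set $\Psi'\supsetneq\Psi$ in \eqref{six} such that
\[
d((X_{\Psi'})_F)<d(X_{\Psi'}).
\]
\end{prop}

\begin{proof}
Suppose not, and put $U=U(X_\Psi)$. We claim that $U_F$ is a sum of Tate motives. By \ref{upper}(a), any other indecomposable summand has the form $U((X_\Sigma)_F)\{j\}$ with $\Sigma\not\subseteq\Psi$. Replacing $\Sigma$ by the 2-index of $G$ over $F(X_\Sigma)$, we may assume that $\Sigma$ is a set $\Psi'\supsetneq\Psi$ in \eqref{six}. Lemma \ref{down} gives $U\simeq U(X_{\Psi'})\{j\}$. This is impossible, because $U_F$ has a Tate summand and $X_{\Psi'}$ is not 2-isotropic over $F$. The claim follows.

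Next we show that $C(X_\Psi)$ has exactly two elements. By Lemma \ref{cells} we only need to consider $(\Theta,\Psi)=(\emptyset,\Lambda)$. Then $U\simeq U(X_1)$ and $C(X_1)\subseteq\{0,18,27,45\}$. Suppose that $18\in C(X_1)$, and take $z$ and $w$ as in Lemma \ref{steenrod}. By Lemma \ref{gap}(1) the class $z$ is rational, hence so is $S^1(z)$. This contradicts Lemma \ref{gap}(2). So $C(X_1)\subseteq\{0,27,45\}$, and by symmetry it is $\{0,27\}$ or $\{0,45\}$.

In every case we have found that $U_F\simeq\FF\oplus\FF\{d\}$ with
\[
d\in\{9,10,12,17,27,33,45,57,78\}.
\]
None of these numbers is allowed by Theorem \ref{binary}.
\end{proof}

\begin{cor} \label{J1000}
If $J(G)=(1,0,0,0)$, then $\ind_2(G)=\Lambda$.
\end{cor}

\begin{proof}
Suppose not. Among the extensions of $k$ over which the 2-index of $G$ does not contain $\Lambda$, choose one where it is maximal, say equal to $\Theta$, and replace $k$ by it. As $G$ is still not 2-split, we still have $J(G)=(1,0,0,0)$. For $i\in\Lambda\setminus\Theta$, the 2-index over $k(X_i)$ contains $\Lambda$ by maximality. It equals $\Lambda$ by Lemma \ref{J.lem}(3), since $X_\Lambda\succeq X_i$. So $G$ jumps from $\Theta$ to $\Lambda$. But $d(\Bor)=3$ over both $k$ and $k(X_\Lambda)$, contradicting Proposition \ref{key}.
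\end{proof}

\begin{prop} \label{cdim}
If $\ind_2(G)$ is $\{8\}$, $\{1\}$ or $\{1,8\}$, then the canonical $2$-dimensions of $X_{\{1,8\}}$ and $X_\Lambda$ depend only on $\ind_2(G)$:
\begin{center}
\begin{tabular}{c|ccc}
$\ind_2(G)$ & $\{8\}$ & $\{1\}$ & $\{1,8\}$\\ \hline
$d(X_{\{1,8\}})$ & $33$ & $12$ & $0$\\
$d(X_\Lambda)$ & $26$ & $19$ & $9$
\end{tabular}
\end{center}
\end{prop}

\begin{proof}
Put $\Theta=\ind_2(G)$. By Lemma \ref{J.lem}(1) we have $J(G)\le J_\Theta$, so $j_4=0$. If $j_2$ were zero, then by \ref{J.def} the $J$-invariant would be $0$ or $(1,0,0,0)$, and Corollary \ref{J1000} excludes the latter. So $j_1\ge j_2=1$. By Lemma \ref{J.lem}(3), the 2-index of $G$ is $\{1,8\}$ over $F:=k(X_{\{1,8\}})$ and $\Lambda$ over $k(X_\Lambda)$. Also $X_6\sim X_7\sim X_\Lambda$, by \eqref{six}.

If $\Theta=\{1,8\}$, then $G$ jumps from $\Theta$ to $\Lambda$, and Lemma \ref{cells} gives $C(X_\Lambda)=\{0,9\}$. Now let $\Theta=\{8\}$, respectively $\{1\}$. Then $G$ jumps from $\Theta$ to $\{1,8\}$, which gives the first row.

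Comparing the polynomials $T_6$ and $T_7$ in \ref{tate}, we find
\[
C(X_\Lambda)\subseteq\{0,9,17,26\},\quad\text{respectively}\quad C(X_\Lambda)\subseteq\{0,9,10,19\}.
\]
The motive $U((X_\Lambda)_F)$ is a summand of $U(X_\Lambda)_F$, and $F(X_\Lambda)$ is purely transcendental over $k(X_\Lambda)$. So the case already treated shows that $9\in C(X_\Lambda)$. By symmetry $d(X_\Lambda)-9$ also lies in $C(X_\Lambda)$. Hence $d(X_\Lambda)$ is either the value in the table or 9.

Suppose that it is 9. Lemma \ref{subadd} gives $d(\Bor)\le9+3$. The tuples $(1,1,1,0)$ and $(2,1,0,0)$ have $d(\Bor)=17$ and $14$, so $J(G)=(1,1,0,0)$. By Lemma \ref{J.lem}(2) this is also $J(G_F)$. Thus neither $d(X_\Lambda)$ nor $d(\Bor)$ drops over $F$. This contradicts Proposition \ref{key} for the jump from $\Theta$ to $\{1,8\}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the Main Theorem}

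Primes will denote objects attached to $G'$. The equivalence of (3) and (4) is the main theorem of \cite{DC17}, and (3) trivially implies (2). By \eqref{split}, (1) implies (2).

\begin{proof}[Proof that \textup{(2)} implies \textup{(1)}]
Condition (2) says that $\Bor\sim\Bor'$. By Rost's theorem \cite[Part~2, Th.~9.10]{GMS}, the kernel of
\[
H^3(k,\Q/\Z(2))\to H^3(k(\Bor),\Q/\Z(2))
\]
is generated by $r(G)$. It contains $15r(G')$, because $G'$ is 2-split over $k(\Bor)$. By symmetry, $15r(G)$ and $15r(G')$ generate the same subgroup.

Let $K$ kill this subgroup. If $G_K$ is 2-split, then $u(G_K)=0=u(G'_K)$. Otherwise both classes are nonzero and both vanish over $K(\Bor)$. By the uniqueness in Semenov's construction \cite[\S\S5, 6, 8]{Se}, $u(G_K)$ is the only nonzero element of $H^5(K,\Z/2\Z)$ that vanishes over $K(\Bor)$. So the two classes are equal.
\end{proof}

\begin{proof}[Proof that \textup{(2)} implies \textup{(3)}]
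Suppose that the 2-indexes differ over some extension. Choose such an extension for which the sum of their cardinalities is as large as possible, and replace $k$ by it. Put $\Theta=\ind_2(G)$ and $\Theta'=\ind_2(G')$. By this choice:
\begin{equation} \label{max}
\parbox{4.2in}{\emph{Over any extension of $k$ where one of the two $2$-indexes grows, they become equal.}}
\end{equation}
Exchanging $G$ and $G'$ if necessary, pick $i\in\Theta'\setminus\Theta$. Put $F=k(X_i)$, and let $\Psi\supseteq\Theta\cup\Theta'$ be the common 2-index of $G_F$ and $G'_F$.

For $j\in\Psi\setminus\Theta$ we have $X_i\succeq X_j$. By \eqref{max}, the 2-index of $G$ over $k(X_j)$ contains $\Theta'$, so $X_j\succeq X_i$. Therefore $G$ jumps from $\Theta$ to $\Psi$, and $X_i\sim X_\Psi$. The same argument shows that $X'_j\sim X_i$ for $j\in\Psi\setminus\Theta'$. So either $\Theta'=\Psi$, or $G'$ jumps from $\Theta'$ to $\Psi$ and $X'_\Psi\sim X_\Psi$.

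We check that $\Psi\neq\Delta$. By (2) we have $\Theta'\ne\Delta$, so $i\in\Lambda$. Again by (2) we have $U(\Bor)\simeq U(\Bor')$, hence
\begin{equation} \label{JJ}
0\ne J(G)=J(G')\le J_{\Theta'}
\end{equation}
by \ref{J.def} and Lemma \ref{J.lem}(1). Thus $j_4=0$, and therefore $j_1\ne0$. Lemma \ref{J.lem}(3) now shows that $G$ is not 2-split over $k(X_\Lambda)$, and so not over $F$.

If $G'$ jumped from $\Theta'$ to $\Psi$, then $d(X_\Psi)=d(X'_\Psi)$, and Lemma \ref{cells} would give $\Theta=\Theta'$. We conclude that $\Theta'=\Psi$. In other words, \emph{the $2$-index of $G'$ is the same over $k$ and over $F$.}

Let $\Psi'\supsetneq\Psi$ be one of the sets in \eqref{six}. By \eqref{max} we have $X_{\Psi'}\sim X'_{\Psi'}$, and this remains true over $F$. If $\Psi'\ne\Delta$, then Proposition \ref{cdim}, applied to $G'$ and to $G'_F$, gives
\[
d(X_{\Psi'})=d(X'_{\Psi'})=d((X'_{\Psi'})_F)=d((X_{\Psi'})_F).
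\]
If $\Psi'=\Delta$, then \eqref{JJ} and Lemma \ref{J.lem}(2) give $J(G_F)=J(G)$, so $d(\Bor_F)=d(\Bor)$. Thus no canonical dimension drops over $F$, contradicting Proposition \ref{key}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Isotropy of groups given by Tits's construction} \label{Tits.sec}

An isotropic group of type $E_8$ with trivial Rost invariant is split \cite[Prop.~12.1(1)]{Ga}. So if $G'$ is 2-isotropic, then $u(G'_K)=0$ whenever it is defined. The Main Theorem therefore yields:

\begin{cor} \label{criterion}
A group $G$ of type $E_8$ is $2$-isotropic if and only if both of the following hold:
\begin{enumerate}
\item $u(G_K)=0$ for every extension $K/k$ that kills $15r(G)$.
\item There is a $2$-isotropic group $G'$ of type $E_8$ with $15r(G')=15r(G)$.
\end{enumerate}
In that case $\ind_2(G)=\ind_2(G')$ for every such $G'$. \qed
\end{cor}

When $15r(G)$ is a sum of two symbols, condition (2) is automatic and condition (1) can be tested over a single field. Let $O$ and $O'$ be octonion algebras with norms $\pi$ and $\pi'$, and write $f_3$ for the degree 3 invariant of an octonion or Albert algebra with values in $H^3(k,\Z/2\Z)$. Let $k(O,O')$ be the function field of the variety of isomorphisms $O\to O'$.

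\begin{cor} \label{two.symbols}
Suppose that $15r(G)=f_3(O)+f_3(O')$. Then $G$ is $2$-isotropic if and only if $u(G)$ vanishes over $k(O,O')$. If it does, then $\ind_2(G)$ is determined by the Witt index of $\pi\perp-\pi'$:
\begin{center}
\begin{tabular}{c|cccc}
\textup{Witt index} & $1$ & $2$ & $4$ & $8$\\ \hline
$\ind_2(G)$ & $\{1\}$ & $\{1,8\}$ & $\Lambda$ & $\Delta$
\end{tabular}
\end{center}
\end{cor}

\begin{proof}
Let $\varphi$ be the 14-dimensional form that is Witt equivalent to $\pi\perp-\pi'$. It lies in $I^3k$, so it comes from a class in $H^1(k,\Spin_{14})$. Let $G'$ be the image of this class under $\Spin_{14}=L_{\{1\}}\subset E_8$. The inclusion has Rost multiplier 1, so $r(G')=f_3(O)+f_3(O')$. The group $G'$ is isotropic and has the same anisotropic kernel as $\Spin(\varphi)$. The Witt index of $\pi\perp-\pi'$ is one of the listed numbers \cite[X.5.13]{Lam}, and by Springer's theorem $\ind_2(G')$ is as in the table.

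It remains to compare the two conditions on $u$. Suppose that $u(G)$ vanishes over $k(O,O')$, and let $K$ kill $15r(G)$. Then $O_K\simeq O'_K$, so the smooth variety of isomorphisms has a $K$-point. By \eqref{split}, $\Bor$ is 2-isotropic over its function field. By specialization $\Bor_K$ is 2-isotropic, that is, $u(G_K)=0$. The converse is clear, and Corollary \ref{criterion} finishes the proof.
\end{proof}

\begin{cor} \label{tits}
Let $G$ be the group of type $E_8$ obtained by Tits's construction from an octonion algebra $O$ and an Albert algebra $A$. Let $O'$ be the octonion algebra with $f_3(O')=f_3(A)$. If $f_5(A)$ is nonzero over $k(O,O')$, then $\ind_2(G)=\emptyset$. Otherwise $\ind_2(G)$ is given by the table in Corollary \ref{two.symbols}.
\end{cor}

\begin{proof}
By \cite[\S2]{GS}, we have $15r(G)=f_3(O)+f_3(A)$, and $u(G_K)=f_5(A)_K$ for every extension $K$ over which this sum vanishes.
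\end{proof}

The value $\{8\}$ does not occur here, in agreement with a theorem of Petrov and Rigby \cite{PR}.

\begin{eg}
Write $f_5(A)=\beta\cdot f_3(O')$ with $\beta\in H^2(k,\Z/2\Z)$. Suppose that $\beta=\gamma+\gamma'$, where $\gamma\cdot f_3(O)=0$ and $\gamma'\cdot f_3(O')=0$. Then $f_5(A)$ vanishes over $k(O,O')$, so $G$ is 2-isotropic. The invariant $f_5(A)$ itself need not be zero.
\end{eg}

\begin{eg}
Let $O$ and $O'$ be octonion algebras over a field $k_0$ such that $\pi\perp-\pi'$ has Witt index 1, and put $k=k_0(a,b)$ for indeterminates $a$, $b$. Take Albert algebras $A_1$, $A_2$ over $k$ with $f_3(A_m)=f_3(O')$ and
\[
f_5(A_1)=0,\qquad f_5(A_2)=(a,b)\cdot f_3(O').
\]
Let $G_m$ be the group constructed from $O$ and $A_m$. Then $15r(G_1)=15r(G_2)$ is nonzero, so $u$ is not defined over $k$ for either group. By Rost's theorem, the only nonzero class of degree 3 killed by $k_0(O,O')$ is $f_3(O)+f_3(O')$. So $f_3(O')$ survives, and taking residues we see that $f_5(A_2)$ is nonzero over $k(O,O')$. Hence $G_1$ has anisotropic kernel of type $D_7$, whereas $G_2$ stays anisotropic over every extension of odd degree.
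\end{eg}

\begin{borel} \label{question}
We do not know whether condition (2) can be dropped from Corollary \ref{criterion} in general. A closely related question is whether $j_4=0$ forces $G$ to be 2-isotropic. Corollary \ref{J1000} gives a positive answer when $j_2=0$.
\end{borel}

\begin{thebibliography}{GHZ}

\bibitem[CGM]{CGM} V.~Chernousov, S.~Gille, and A.~Merkurjev, \emph{Motivic decomposition of isotropic projective homogeneous varieties}, Duke Math. J. \textbf{126} (2005), 137--159.

\bibitem[DC1]{DC13} C.~De~Clercq, \emph{A going down theorem for Grothendieck Chow motives}, Q. J. Math. \textbf{64} (2013), 721--728.

\bibitem[DC2]{DC17} C.~De~Clercq, \emph{\'Equivalence motivique des groupes alg\'ebriques semisimples}, Compos. Math. \textbf{153} (2017), 2195--2213.

\bibitem[DCG]{DCG} C.~De~Clercq and S.~Garibaldi, \emph{Tits $p$-indexes of semisimple algebraic groups}, J. Lond. Math. Soc. (2) \textbf{95} (2017), 567--585.

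\bibitem[EKM]{EKM} R.~Elman, N.~Karpenko, and A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Colloquium Publications, vol.~56, Amer. Math. Soc., 2008.

\bibitem[Ga]{Ga} S.~Garibaldi, \emph{Orthogonal involutions on algebras of degree $16$ and the Killing form of $E_8$}, Contemp. Math. \textbf{493} (2009), 131--162.

\bibitem[GMS]{GMS} S.~Garibaldi, A.~Merkurjev, and J-P. Serre, \emph{Cohomological invariants in Galois cohomology}, University Lecture Series, vol.~28, Amer. Math. Soc., 2003.

\bibitem[GPS]{GPS} S.~Garibaldi, V.~Petrov, and N.~Semenov, \emph{Shells of twisted flag varieties and the Rost invariant}, Duke Math. J. \textbf{165} (2016), 285--339.

\bibitem[GS]{GS} S.~Garibaldi and N.~Semenov, \emph{Degree $5$ invariant of $E_8$}, Int. Math. Res. Not. (2010), 3746--3762; arXiv:0903.0304.

\bibitem[GHZ]{GHZ} N.~Geldhauser, A.~Henke, and M.~Zhykhovich, \emph{Motives, cohomological invariants and the Freudenthal magic square}, arXiv:2603.10617.

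\bibitem[Ho]{Ho} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015), 173--226.

\bibitem[IV]{IV} O.~Izhboldin and A.~Vishik, \emph{Quadratic forms with absolutely maximal splitting}, Contemp. Math. \textbf{272} (2000), 103--125.

\bibitem[Kac]{Kac} V.~Kac, \emph{Torsion in cohomology of compact Lie groups and Chow rings of reductive algebraic groups}, Invent. Math. \textbf{80} (1985), 69--79.

\bibitem[Ka1]{Ka:ICM} N.~Karpenko, \emph{Canonical dimension}, Proceedings of the International Congress of Mathematicians (Hyderabad, 2010), vol.~II, 146--161.

\bibitem[Ka2]{Ka:hyp} N.~Karpenko, \emph{Hyperbolicity of orthogonal involutions}, Doc. Math., Extra Volume: Andrei A. Suslin's Sixtieth Birthday (2010), 371--392.

\bibitem[Ka3]{Ka:upper} N.~Karpenko, \emph{Upper motives of algebraic groups and incompressibility of Severi--Brauer varieties}, J. Reine Angew. Math. \textbf{677} (2013), 179--198.

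\bibitem[Lam]{Lam} T.Y.~Lam, \emph{Introduction to quadratic forms over fields}, Graduate Studies in Mathematics, vol.~67, Amer. Math. Soc., 2005.

\bibitem[Mac]{Mac} I.G.~Macdonald, \emph{The Poincar\'e series of a Coxeter group}, Math. Ann. \textbf{199} (1972), 161--174.

\bibitem[PR]{PR} V.~Petrov and S.~Rigby, \emph{The Allison--Faulkner construction of $E_8$}, Canad. Math. Bull. \textbf{65} (2022), 686--701.

\bibitem[PS1]{PS10} V.~Petrov and N.~Semenov, \emph{Generically split projective homogeneous varieties}, Duke Math. J. \textbf{152} (2010), 155--173.

\bibitem[PS2]{PS21} V.~Petrov and N.~Semenov, \emph{Hopf-theoretic approach to motives of twisted flag varieties}, Compos. Math. \textbf{157} (2021), 963--996.

\bibitem[PSZ]{PSZ} V.~Petrov, N.~Semenov, and K.~Zainoulline, \emph{$J$-invariant of linear algebraic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{41} (2008), 1023--1053.

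\bibitem[Se]{Se} N.~Semenov, \emph{Motivic construction of cohomological invariants}, Comment. Math. Helv. \textbf{91} (2016), 163--202.

\bibitem[Ti]{Ti} J.~Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. \textbf{9} (1966), 33--62.

\bibitem[Vo]{Vo} V.~Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. (2) \textbf{174} (2011), 401--438.

\end{thebibliography}

\end{document}
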